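\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator*{\osc}{osc}
\title[Hydrodynamics with unknown invariant measures]{Hydrodynamic behavior of non-gradient systems with unknown invariant measures: diffusive regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We consider one-dimensional Ginzburg--Landau lattice models in which the current across a bond is an arbitrary smooth antisymmetric function of the two adjacent densities, close to the linear one. Outside an explicit exceptional family, these dynamics are not of gradient type and have no invariant product measure. We prove that, under diffusive scaling, the density converges to the solution of a nonlinear heat equation. The perturbation acts on every bond and its strength does not depend on the scaling parameter. The result holds for every bounded initial profile, with no entropy assumption. The proof is an induction on scales and uses no invariant measure.
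\end{abstract}
\maketitle

\section{Introduction}

A basic question about a conservative system is how a change in its microscopic rules affects its hydrodynamic equation. Cardoso, Gon\c calves and Jim\'enez-Oviedo \cite{CGJ} answered it for the symmetric exclusion process with long jumps, when the bonds that cross the origin are slowed down; see \cite{CGJ2,CGJ3} for the super-diffusive and the multidimensional cases. Their perturbation preserves the Bernoulli measures, and their replacement lemmas are proved through the entropy and the Dirichlet form relative to these measures.

A typical perturbation of the rates preserves no known measure. Its stationary states are expected to have long-range correlations \cite{GLMS}, and one still expects a nonlinear heat equation as long as the rules do not distinguish left from right. The classical methods do not apply in this situation. The entropy method \cite{GPV}, the relative entropy method \cite{Yau} and the non-gradient method \cite{Var,VY} all start from a known family of invariant measures, see \cite{KL}. The same is true of recent work on non-gradient systems, such as \cite{BS,FGW}.

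Hydrodynamic limits without such knowledge are available in a few settings. In the Euler scaling, attractiveness is enough \cite{Sep,BGRS}. In the diffusive scaling one can treat equations in divergence form with a monotone flux \cite{CDS}, a structure that plays the role of the gradient condition. Bricmont and Kupiainen \cite{BK2} derived a linear diffusion equation for the spreading of energy in weakly coupled maps. The difficulty in the general case is the following. The microscopic current is of order one, while the macroscopic motion is produced by its mean, which is of order $1/n$. One must therefore compute a first-order correction around a state which is itself unknown.

In this article we solve this problem for an open set of one-dimensional models. We work with the continuous-spin counterpart of the symmetric exclusion process, the linear Ginzburg--Landau model, whose mean density solves the same discrete heat equation. We replace its current $a-b$, on every bond, by any smooth antisymmetric function $j(a,b)$ whose derivatives are close to those of $a-b$. Theorem \ref{main} states that the density then follows
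\[
\partial_t\varrho=\partial_u\big(D(\varrho)\,\partial_u\varrho\big),
\]
where $D(\rho)$ is the diffusivity of an infinitesimal mass added to the system at density $\rho$. To our knowledge, this is the first derivation of a nonlinear diffusion equation for a non-gradient system whose invariant measures are unknown. The theorem is perturbative, and the proof uses continuous spins and nearest-neighbor bonds. We do not prove the corresponding statement for exclusion processes.

Let us describe the argument. The added mass performs a random walk in the evolving density field. Suppose that on a scale $L$ its mean displacement is much smaller than $L$. This displacement is an odd function of the field. After a time $kL^2$ the field around the walk is symmetric up to its curvature, which has relative size $k^{-3/4}$. Hence the mean displacement on the scale $KL$ is only about $K^{1/2}$ times the one on the scale $L$, and the bias becomes relatively smaller. To iterate this one needs the field to be regular with very high probability. We obtain the regularity from a comparison principle for the height function, which is carried along in the induction.

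Inductions of this kind were introduced for random walks in random environments by Bricmont and Kupiainen \cite{BK1} and by Sznitman and Zeitouni \cite{SZ}. There the law of the environment and its independence properties are given; here they have to be extracted from the walk itself. The use of the linearized dynamics in hydrodynamics goes back to Fritz \cite{Fri}. We also borrow the perturbed test function argument of \cite{Eva,BaS}, the counting of intersections of \cite{Ang,AC}, and the Bismut--Elworthy--Li formula \cite{EL}.

\textbf{Outline of the article:} Section \ref{s2} contains the model and the main theorem. In Section \ref{s3} we state the estimates that are propagated from scale to scale, and in Section \ref{s4} we deduce the theorem from them. Sections \ref{s5} and \ref{s6} deal with the regularity of the field and with the walk. The induction is closed in Section \ref{s7}. Standard tools are collected in Appendix \ref{app}.

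\section{The model and hydrodynamics}\label{s2}

\subsection{The model}
A configuration is a function $\eta:\Z\to\R$ of polynomial growth. Let $(B_t(x))_{t\in\R}$, $x\in\Z$, be independent two-sided Brownian motions. The dynamics is
\begin{equation}\label{sde}
d\eta_t(x)=\big[j(\eta_t(x-1),\eta_t(x))-j(\eta_t(x),\eta_t(x+1))\big]dt+\sqrt2\,\big[dB_t(x)-dB_t(x-1)\big].
\end{equation}
We assume that $j\in C^2(\R^2)$ and that, for some $\varepsilon\le1/2$,
\begin{equation}\label{ass}
j(a,b)=-j(b,a),\qquad \|\partial_1j-1\|_\infty\le\varepsilon,\qquad \|\nabla^2j\|_\infty\le1.
\end{equation}
The drift is Lipschitz, so \eqref{sde} has a unique strong solution of polynomial growth. The dynamics is invariant under translations $\tau_z\eta=\eta(z+\cdot)$ and, by antisymmetry, under reflections of $\Z$.

\begin{rem}
The classical models have $j(a,b)=V'(a)-V'(b)$. No other $j$ is of gradient type, since the total current on a large ring vanishes identically only if $\partial_1\partial_2j=0$.

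No other $j$ has a smooth invariant density $\prod_xe^{-V(\eta(x))}$ on a ring of even length either. To see this, put $k=j-V'(a)+V'(b)$ and
\[
R(a,b)=e^{V(a)+V(b)}(\partial_a-\partial_b)\big(ke^{-V(a)-V(b)}\big).
\]
Invariance means that $\sum_xR(\eta(x),\eta(x+1))=0$. As $R$ is symmetric, alternating configurations give $R=0$. Then $ke^{-V(a)-V(b)}$ is antisymmetric and depends only on $a+b$, so $k=0$. A simple non-classical example is $j(a,b)=a-b+\varepsilon\sin(a-b)$.
\end{rem}

\subsection{Notation}
The \emph{height function} is defined, up to an additive constant, by $h_t(x)-h_t(x-1)=\eta_t(x)$ and
\begin{equation}\label{height}
dh_t(x)=-j(\eta_t(x),\eta_t(x+1))\,dt+\sqrt2\,dB_t(x).
\end{equation}

Given the trajectory $\omega=(\eta_t)$, a \emph{walk} jumps from $x$ to each neighbor $y$ at rate $\partial_1j(\eta_t(x),\eta_t(y))$. It does not affect the field. We write $X^{u,z}$ for a walk started from $z$ at time $u$, and $X=X^{0,0}$. Different walks are independent given $\omega$. The conditional law given $\omega$ is denoted by $P^\omega$, with expectation $E^\omega$. The joint law of the field started from $\eta$ and of the walks is $\PP_\eta$, or simply $\PP$, and their filtration is $(\F_t)$. We write $\PP_\rho$ when $\eta\equiv\rho$.

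The forward equation of the walk is the linearization of \eqref{sde}. Therefore
\begin{equation}\label{J}
J_{u,t}(y,z):=\frac{\partial h_t(y)}{\partial h_u(z)}=P^\omega(X^{u,z}_t\le y)-P^\omega(X^{u,z+1}_t\le y).
\end{equation}
By the maximum principle, $J_{u,t}$ is a stochastic matrix.

\subsection{The hydrodynamic equation}
\begin{definition}
Let $D:\R\to[1/2,2]$ be continuous, let $\Phi'=D$ and let $g\in L^\infty(\R)$. A bounded function $\varrho$ on $[0,T]\times\R$ is a weak solution of
\begin{equation}\label{pde}
\partial_t\varrho=\partial_u(D(\varrho)\partial_u\varrho),\qquad\varrho(0,\cdot)=g,
\end{equation}
if, for all $t\le T$ and $G\in C_c^\infty(\R)$,
\[
\int_\R[\varrho(t,u)-g(u)]G(u)\,du=\int_0^t\!\!\int_\R\Phi(\varrho(s,u))G''(u)\,du\,ds.
\]
\end{definition}
Existence and uniqueness are recalled in Appendix \ref{app}.

\subsection{The main result}
Put $H_0(u)=\int_0^ug$. A sequence of random initial configurations, independent of the noise, is \emph{associated to $g$} if their height functions, normalized by $h^n_0(0)=0$, satisfy
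\begin{equation}\label{assoc}
\sup_{x\in\Z}\frac{|h^n_0(x)-nH_0(x/n)|}{n+|x|}\longrightarrow0\quad\text{in probability.}
\end{equation}
Deterministic configurations are allowed. So are independent variables with bounded variances whose means are the averages of $g$ over the cells $[\frac{x-1}n,\frac xn]$.

\begin{thm}[Hydrodynamic limit]\label{main}
There is a universal $\varepsilon_0>0$ such that the following holds for every $j$ satisfying \eqref{ass} with $\varepsilon\le\varepsilon_0$.
\begin{enumerate}
\item The limit $D(\rho)=\lim_{t\to\infty}\E_\rho[X_t^2]/(2t)$ exists for every $\rho\in\R$. The function $D$ takes values in $[1/2,2]$ and is uniformly H\"older continuous.
\item Let $g\in L^\infty(\R)$ and let the initial configurations be associated to $g$. Then, for all $T>0$ and $G\in C_c^1(\R)$,
\[
\sup_{t\le T}\Big|\frac1n\sum_x\eta^n_{tn^2}(x)G(\tfrac xn)-\int_\R\varrho(t,u)G(u)\,du\Big|\longrightarrow0\quad\text{in probability,}
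\]
where $\varrho$ is the unique weak solution of \eqref{pde}.
\end{enumerate}
\end{thm}

\section{Multiscale estimates}\label{s3}

We fix the exponents
\[
\kappa=10^{-1},\quad\gamma=10^{-3},\quad\delta=10^{-5},\quad\sigma=10^{-8},\quad p=12/\sigma.
\]
For a real number $L\ge1$ let
\[
m_L(r)=L^{-\sigma}(r\vee L^{1/4})^{1/2+10\sigma}.
\]
Let $\|\eta\|_{L,\rho}$ be the smallest constant $c$ such that, for all intervals $I\subset\Z$ with $|I|\le L$,
\[
\Big|\sum_{x\in I}(\eta(x)-\rho)\Big|\le c\,m_L(|I|)\Big(1+\frac{\operatorname{dist}(0,I)}{L^p}\Big).
\]
We drop the index $\rho$ when it is fixed.

\begin{definition}
The scale $L$ is \emph{good} if for every $\rho\in\R$ there is $D_L(\rho)>0$ with the following properties. First, if $\|\eta\|_{L,\rho}\le1$ and $t\le L^2$, then
\begin{align}
\PP_\eta\big(\textstyle\sup_{s\le L^2}|X_s|>10L\big)&\le1/2,\tag{G1}\\
|\E_\eta X_t|&\le L^{1-2\kappa},\tag{G2}\\
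|\E_\eta X_t^2-2D_L(\rho)t|&\le L^{2-\kappa},\tag{G3}\\
\E_\eta\big[(E^\omega X_t)^2\big]&\le L^{2-\kappa}.\tag{G4}
\end{align}
Second, let $f\in C^3(\R)$ satisfy $|f'|,|f''|,|f'''|\le1$, and put
\begin{equation}\label{Theta}
\Theta_t(x)=\rho x+L^{1/2+\sigma}\big(e^{tL^{-2}D_L(\rho)\partial^2}f\big)(x/L).
\end{equation}
Then the solution of \eqref{height} with $h_0=\Theta_0$ satisfies
\begin{equation}
\PP\Big(\sup_{|x|\le L,\ t\le L^2}|h_t(x)-\Theta_t(x)|>L^{1/2+\sigma/2}\Big)\le\exp(-L^{\sigma/10}).\tag{G5}
\end{equation}
\end{definition}

Suppose that all scales in $[L,L']$ are good. We apply (G3) to $\eta\equiv\rho$ for pairs of scales whose ratio is at most two, and sum. This gives
\begin{equation}\label{cauchy}
|D_L(\rho)-D_{L'}(\rho)|\le CL^{-\kappa}.
\end{equation}

\begin{prop}\label{base}
Let $L_*$ be large enough. For every $N_0\ge L_*$ there is $\varepsilon_0>0$ such that, if $\varepsilon\le\varepsilon_0$, all scales in $[L_*,N_0]$ are good with $D_L\equiv1$.
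\end{prop}
\begin{proof}
The rates of the walk are within $\varepsilon$ of $1$, whatever the field is. This gives (G1)--(G4) for small $\varepsilon$.

For $\varepsilon=0$ the solution $h^0$ in (G5) is Gaussian. Its mean is $\Theta+O(1)$ and its variance is $O(L)$. For $L\ge L_*$ it thus satisfies (G5) with both the threshold and the probability divided by two. Next, $|j(a,b)-(a-b)|\le\varepsilon|a-b|$. Hence $h-h^0$ solves an equation of the form \eqref{lin} with a source bounded by $\varepsilon|\Delta h^0|$, where $\Delta$ is the discrete Laplacian. So $h-h^0\to0$ in probability on the set in (G5) as $\varepsilon\to0$, uniformly in $j$, $\rho$, $f$ and $L\le N_0$.
\end{proof}

\begin{prop}[Induction step]\label{step}
There are universal constants $L_*$ and $N_0$ such that the following holds. If $N\ge N_0$, all scales in $[L_*,N^{1-\sigma/2}]$ are good, and $D_{L_*}\equiv1$, then $N$ is good.
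\end{prop}

The two propositions show that all scales $L\ge L_*$ are good when $\varepsilon\le\varepsilon_0$. Proposition \ref{step} is proved in Section \ref{s7}.

\medskip
\textbf{Standing assumptions and conventions.} From now on $N$ is large, and
\[
N_1=N^{1-\sigma/2},\qquad s_0=N^{\sigma/10},\qquad t_0=N^{3/5}.
\]
We assume that all scales in $[L_*,N_1]$ are good and that $D_{L_*}\equiv1$. We put $\bar D=D_{N_1}$. By \eqref{cauchy}, $|\bar D-1|\le CL_*^{-\kappa}$, which we take smaller than $1/10$. The value of $L_*$ is fixed in Lemma \ref{decay}.

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability at most $C_kN^{-k}$ for every $k$. We write $Y\prec Z$ if $|Y|\le N^\zeta Z$ w.o.p. for every $\zeta>0$. For deterministic quantities this means $|Y|\le C_\zeta N^\zeta Z$. A quantity is \emph{negligible} if it is $\prec N^{-k}$ for every $k$. The constants do not depend on $N$, $j$, $\rho$ or the initial configuration. This is possible because (G1)--(G5) contain no unspecified constant.

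Bounds with $\prec$ can be used simultaneously for polynomially many variables. They also pass to expectations and conditional expectations, up to negligible errors, when the variables have moments bounded by powers of $N$. This will always be the case, because of Lemma \ref{crude} and because walks jump at rate at most $3$.

\section{Characterization of the limit}\label{s4}

A rectangle $Q$ is the product of an interval of $\Z$ and an interval of time. Its parabolic boundary $\partial Q$ consists of its bottom and its two sides. A \emph{solution in $Q$} is a continuous function that satisfies \eqref{height} at the interior sites. All solutions are driven by the same noise.

\begin{lem}[Comparison]\label{comp}
Let $N^{\sigma/50}\le S\le N$ and $S^{1/2+2\sigma}\le A\le S$. Let $Q$ be a rectangle with sides at most $N^{10}$. Let $\Psi(x,t)$ be a smooth deterministic function such that, on the convex hull of $Q$ and for some $C_1\ge1$,
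\[
|\partial_x^i\partial_t^l\Psi|\le\frac{C_1A}{S^{i+2l}}\quad(2\le i+2l\le4),\qquad
\partial_t\Psi-\bar D(\partial_x\Psi)\,\partial_x^2\Psi\ge\frac{A}{C_1S^2}.
\]
Then w.o.p. every solution $h$ in $Q$ satisfies
\[
\max_Q(h-\Psi)\le\max_{\partial Q}(h-\Psi)+AS^{-\sigma}.
\]
The symmetric statement holds for strict subsolutions. The constants may depend on $C_1$.
\end{lem}
\begin{proof}
Let $M=100C_1$. Define $s$ by $s^{-3/2+\sigma}=MA/S^2$, and put $\Lambda=s^{1/2+\sigma}$. Then $cS^{2/3}\le s\le S^{1-2\sigma/3}$. So $s$ is good, and $\Lambda=MA(s/S)^2\le AS^{-\sigma}$.

Let $(x_1,t_1)\in Q$, where $t_1$ belongs to a grid of mesh at most one that contains the top time of $Q$. Use the coordinates $y=(x-x_1)/s$ and $\tau=(t-t_1)/s^2$. For $|y|,|\tau|\le1$, Taylor's formula gives
\[
\Psi=\ell(x)+\Lambda\big(\tfrac q2y^2+r\tau+o(1)\big)\quad\text{in }Q.
\]
Here $\ell$ is affine with some slope $\rho$, and $|q|,|r|\le1/100$. By \eqref{cauchy}, $r-D_s(\rho)q\ge1/(2C_1M)$.

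Choose $f$ as in (G5) with $f(y)=\frac q2y^2+\frac1{100}y^4$ on $[-1,1]$. Let $\tau_0>0$ be a small constant. Let $h'$ be the solution on $\Z$ started at $\tau=-\tau_0$ from $\ell+\Lambda(f-r\tau_0)$. Put $Q'=Q\cap\{|y|\le1,\ -\tau_0\le\tau\le0\}$. By (G5), w.o.p. and for all $(x_1,t_1)$ at once,
\[
\Lambda^{-1}(h'-\Psi)=e^{vD_s(\rho)\partial^2}f(y)-\tfrac q2y^2-rv+o(1)\quad\text{in }Q',\qquad v=\tau+\tau_0.
\]
If $\tau_0$ is small, the right-hand side is at least $-1$ everywhere, and at least $-o(1)$ when $v=0$ or $|y|\ge1/2$. At $y=0$ and $t\in[t_1-1,t_1]$ it equals $(D_s(\rho)q-r)\tau_0+O(\tau_0^{3/2})+o(1)\le-c$, with $c>0$.

Suppose that $\mu=\max_Q(h-\Psi)$ exceeds the maximum over $\partial Q$ by more than $\Lambda$. Choose $(x_1,t_1)$ such that $\mu$ is attained at $x_1$ at a time in $[t_1-1,t_1]$. At that point $h-h'\ge\mu+c\Lambda$. On the other hand $h-h'\le\mu+o(\Lambda)$ on $\partial Q'$. This contradicts Lemma \ref{mp}(a).
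\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{base} and \ref{step}, all large scales are good. By \eqref{cauchy}, $D_L$ converges to a function $D$, with $\|D_L-D\|_\infty\le CL^{-\kappa}$. By (G3), $D$ is the limit in the statement. If $|\rho-\rho'|\le L^{-1/2}$, the configuration $\eta\equiv\rho'$ has $\|\eta\|_{L,\rho}\le1$. Then (G3) gives $|D_L(\rho)-D_L(\rho')|\le L^{-\kappa}$. So $D$ is H\"older continuous with exponent $2\kappa$, and (1) is proved.

Let $\tilde H_0$ be a mollification of $H_0$, and let $D^k\to D$ be mollifications of $D$. Let $H^k$ solve $\partial_tH=D^k(\partial_uH)\partial_u^2H$ with initial condition $\tilde H_0$. By Lemma \ref{pdelem}, $\sup_k\|\partial_u^2H^k\|_\infty<\infty$. Fix $\theta>0$. If $k$ is large and $\theta'\in(0,\theta)$ is small, then
\[
U=H^k+\theta'\sqrt{1+u^2}+\theta t\qquad\text{satisfies}\qquad\partial_tU-D(\partial_uU)\partial_u^2U\ge\theta/2.
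\]
We apply Lemma \ref{comp} with $N=S=A=n$, $\Psi(x,t)=nU(t/n^2,x/n)$ and $Q=[-n^6,n^6]\times[0,Tn^2]$. By \eqref{assoc} and Lemma \ref{crude}, we have $h^n-\Psi\le n\|H_0-\tilde H_0\|_\infty$ on $\partial Q$ with probability tending to one. The lower bound is symmetric. Hence, with probability tending to one,
\[
\big|n^{-1}h^n_{tn^2}(x)-H^k(t,x/n)\big|\le\|H_0-\tilde H_0\|_\infty+\theta(2+T+|x|/n)
\]
for all $|x|\le n^6$ and $t\le T$. We sum by parts against $G$. Then we let $n\to\infty$, $k\to\infty$, $\theta\to0$ and $\tilde H_0\to H_0$, in this order. By Lemma \ref{pdelem}, this proves (2).
\end{proof}

\section{Regularity estimates}\label{s5}

Fix $\rho$ and write $\psi_t(x)=h_t(x)-\rho x$. Given a point $(x,t)$, let $Q_S=[x-S,x+S]\times[t-S^2,t]$. The next lemma assumes nothing about the solution on scales smaller than $S$. This is what allows the field to recover from rare irregularities.

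\begin{lem}\label{decay}
If $L_*$ is large enough, there is a universal $\theta\in(0,1/10)$ with the following property. Let $S$ and $A$ be as in Lemma \ref{comp}, and fix $(x,t)$. Then w.o.p. every solution with $\osc_{Q_S}\psi\le A$ satisfies $\osc_{Q_{\theta S}}\psi\le\theta^{3/4}A$.
\end{lem}
\begin{proof}
We may assume that $|\psi|\le A$. We use rescaled coordinates $(y,\tau)\in[-1,1]\times[0,1]$ on $Q_S$. In this proof $C$ does not depend on $\theta$.

Let $b$ range over a grid of $[-1/2,1/2]$ of mesh at most $\theta$ that contains the endpoints. Put
\[
\Gamma_b(y,\tau)=10\operatorname{erf}\Big(\frac{y-b}{2\sqrt\tau}\Big).
\]
This is the solution of the heat equation started from a step at $b$. Let $\rho x+\psi^b$ be the solution in $Q_S$ with $\psi^b=A\Gamma_b$ on $\partial Q_S$.

By smoothing the step we obtain smooth solutions $\Gamma^-\le\Gamma_b\le\Gamma^+$ of the heat equation with $\Gamma^+-\Gamma^-\le C\theta$ for $\tau\ge1/2$. Take $L_*$ so large that $\|\bar D-1\|_\infty\|\partial_y^2\Gamma^\pm\|_\infty\le\theta/2$. Then Lemma \ref{comp} applies to $\rho x+A(\Gamma^\pm\pm\theta\tau)$. It shows that w.o.p.
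\begin{equation}\label{stepapprox}
|\psi^b-A\Gamma_b|\le C\theta A\qquad\text{for }\tau\ge1/2.
\end{equation}

Let $\tau\ge1/2$ and $-1/10\le y<y'\le1/10$. Since $10\operatorname{erf}(1/5)>2$, we have $\psi^{-1/2}>\psi>\psi^{1/2}$ at $(y,\tau)$. So there are consecutive grid points $b<b'$ with $\psi^b>\psi\ge\psi^{b'}$ at $(y,\tau)$. The difference $\psi^b-\psi$ is negative on the left side of $Q_S$, is positive on the right side, and changes sign once on the bottom. By Lemma \ref{mp}(b), $\psi\le\psi^b$ at $(y',\tau)$. Together with \eqref{stepapprox}, this bounds $\psi(y',\tau)-\psi(y,\tau)$ from above. The functions $-\Gamma_b$ give the bound from below. Thus
\[
|\psi(y',\tau)-\psi(y,\tau)|\le C(|y-y'|+\theta)A.
\]

It remains to control the variation in time. Let $\tau_*=1-\theta^2$. On the parabolic boundary of $[-\frac1{10},\frac1{10}]\times[\tau_*,1]$ we have
\[
|\psi-\psi(0,\tau_*)|\le CA\Big(\theta+\frac{y^2+3(\tau-\tau_*)}\theta\Big).
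\]
By Lemma \ref{comp} the same bound holds inside, up to $o(A)$. Hence $\osc_{Q_{\theta S}}\psi\le C\theta A$. We choose $\theta$ so that $C\theta\le\theta^{3/4}$.
\end{proof}

\begin{prop}\label{reg}
If $\|\eta_0\|_N\le2$, then w.o.p.
\[
\|\tau_z\eta_t\|_s\le1\qquad\text{for all }|z|\le N^5,\quad t\in[t_0,3N^2],\quad s\in[s_0,N_1].
\]
\end{prop}
\begin{proof}
By Lemma \ref{crude}, w.o.p.
\begin{equation}\label{rough}
|\psi_t(x)-\psi_0(x)|\le N^5(1+|x|/N^p)\qquad\text{for all }x\in\Z,\ t\le4N^2.
\end{equation}
Since $(N/s)^p\ge N^6$, this gives the required bound for the intervals at distance at least $N^p$ from the origin.

Let $|x_0|\le3N^p$ and $S\in[N^{3/10},N]$. Let $A=Cm_N(S)$ with $C$ large. On the parabolic boundary of $\{|x-x_0|\le N^5\}\times[0,4S^2]$ we have
\[
|\psi_t(x)-\psi_0(x_0)|\le A\Big(1+\frac{(x-x_0)^2+3t}{S^2}\Big).
\]
This follows from $\|\eta_0\|_N\le2$ on the bottom and from \eqref{rough} on the sides. By Lemma \ref{comp}, w.o.p.
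\begin{equation}\label{top}
|\psi_t(x_0)-\psi_0(x_0)|\le Cm_N(S)\qquad\text{for }t\le4S^2.
\end{equation}

Now let $|x|\le2N^p$, let $t\in[t_0,4N^2]$ be an integer, and put $S=\sqrt t\wedge N$. By \eqref{top}, $\osc_{Q_S}\psi\le A_0:=Cm_N(S)$. We apply Lemma \ref{decay} successively on the scales $\theta^iS$, with the amplitudes
\[
A_i=\max\big\{\theta^{3i/4}A_0,\ (\theta^iS)^{1/2+2\sigma}\big\}.
\]
For $s_0^{1/4}\le r\le S$ and $t'\in[t-1,t]$ we obtain
\[
\osc_{[x-r,x+r]}\psi_{t'}\le CN^{-\sigma}r^{1/2+10\sigma}+Cr^{1/2+2\sigma}.
\]
For $S\le r\le N$ the same bound follows directly from \eqref{top}. If $r\ge s^{1/4}$, the right-hand side is at most $C\big((s/N)^\sigma+s^{-\sigma}\big)m_s(r)\le m_s(r)$. Shorter intervals are covered by the case $r=s^{1/4}$.
\end{proof}

\section{Useful estimates on the walk}\label{s6}

In this section $\|\eta_0\|_N\le2$, all times are at most $3N^2$, and all walks start in $[-N^4,N^4]$. By Proposition \ref{reg} and the Markov property, w.o.p. we may apply (G1)--(G4) to such a walk at any time after $t_0$ and on any scale in $[s_0,N_1]$. We write $\bar D$ for $\bar D(\rho)$.

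\subsection{Gaussian approximation}

\begin{lem}\label{loc}
For $t_0\le u\le t$ we have $\sup_{u\le v\le t}|X_v^{u,z}-z|\prec\sqrt{t-u}+s_0$. For $u<t_0$ the same holds with $t_0$ added to the right-hand side.
\end{lem}
\begin{proof}
Let $s\in[s_0,N_1]$. Consider the successive times at which the walk has moved by more than $10s$ since the previous such time. By (G1) and the strong Markov property, $k$ of them occur within a time $s^2$ with probability at most $2^{-k}$, up to a negligible term. This proves the claim for $t-u\le N_1^2$.

A longer interval is cut into $O(N^\sigma)$ pieces of length at most $N_1^2$. The increments are $\prec N_1$, and by (G2) their conditional means are $\prec N_1^{1-2\kappa}$. We conclude by Burkholder's inequality. Finally, the number of jumps before time $t_0$ is $\prec t_0$.
\end{proof}

Let $q_t$ be the law of a centered Gaussian variable with variance $2\bar Dt$, rounded to the nearest integer. Let $\mathcal P_t$ be the convolution with $q_t$.

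\begin{lem}\label{clt}
\begin{enumerate}
\item[(a)] Let $Y,Y'$ be two walks, $u\ge t_0$ and $S\ge s_0^2$. Given $\F_u$, the increment of $Y'-Y$ over $[u,u+S^2]$ is at Kolmogorov distance $\prec S^{-\gamma}$ from a centered Gaussian variable with variance $4\bar DS^2$. Moreover,
\[
\PP\big(Y,Y'\text{ do not meet during }[u,u+S^2]\,\big|\,\F_u\big)\prec|Y_u-Y'_u|/S+S^{-\gamma}.
\]
\item[(b)] If $\sqrt t\ge N^{7/10}$, then $\E\sup_y\big|P^\omega(X^{0,z}_t-z\le y)-q_t((-\infty,y])\big|\prec t^{-\gamma/2}$.
\item[(c)] Let $w:\Z\to\R$ satisfy $|w(z)-w(z-1)|\le\lambda(1+|z|/N^p)$. Let $W\subset[-2N^3,2N^3]$ be an interval of length at most $N$. Then, for all $t$,
\[
\E\sup_{y\in W}|J_{0,t}w(y)-\mathcal P_tw(y)|\prec\lambda N^{1-\gamma/2}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Cut $[u,u+S^2]$ into $\lceil S^\kappa\rceil$ intervals of equal length $\ell^2$. Then $\ell\in[s_0,N_1]$. Let $\xi,\xi'$ be the increments of the two walks over one interval, and condition on its past. By (G2), (G3) and \eqref{cauchy}, the means are $\prec\ell^{1-2\kappa}$, and the second moments differ from $2\bar D\ell^2$ by $\prec\ell^{2-\kappa}$. The walks are independent given $\omega$. So (G4) and the Cauchy--Schwarz inequality show that the mean of $\xi\xi'$ is $\prec\ell^{2-\kappa}$. By Lemma \ref{loc}, the third absolute moments are $\prec\ell^3$.

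Lindeberg's telescoping argument now gives, for $f\in C_b^3(\R^2)$ and a standard Gaussian vector $Z$,
\begin{equation}\label{lind}
\E\Big[f\Big(\frac{Y_{u+S^2}-Y_u}S,\frac{Y'_{u+S^2}-Y'_u}S\Big)\Big|\F_u\Big]-\E f\big(\sqrt{2\bar D}\,Z\big)
\prec\|f\|_{C^3}\Big(\frac S\ell\,\ell^{-2\kappa}+\ell^{-\kappa}+\frac\ell S\Big).
\end{equation}
The last factor is $O(S^{-\kappa/2})$. If $S\ge N^{7/10}$, the same bound holds with $u=0$, since the interval $[0,t_0]$ contributes an error $\prec\|f\|_{C^3}\,t_0/S$.

(a) For the first claim we smooth the indicator of a half-line on the scale $S^{-\gamma}$ and use \eqref{lind}. After they meet, the two walks are exchangeable, and they cannot cross without meeting. So if $Y_u<Y'_u$, the probability of not meeting equals the conditional mean of $\operatorname{sign}(Y'_{u+S^2}-Y_{u+S^2})$. The second claim follows from the first.

(b) Let $S=\sqrt t$. Let $f_1$ be a smoothed indicator as above, minus its Gaussian mean. We apply \eqref{lind} to $f_1\otimes f_1$ and to two walks started from $z$. This gives
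\[
\E\Big[\big(E^\omega f_1\big((X_t^{0,z}-z)/S\big)\big)^2\Big]\prec S^{3\gamma-\kappa/2}.
\]
We use this for the $O(S^{2\gamma})$ thresholds in $S^{-\gamma}\Z\cap[-S^\gamma,S^\gamma]$. Distribution functions are monotone, so the expectation in (b) is $\prec S^{-\gamma}+S^{4\gamma-\kappa/4}\le2S^{-\gamma}$.

(c) By \eqref{J},
\[
J_{0,t}w(y)-w(y)=\sum_z\big(w(z)-w(z-1)\big)\big(P^\omega(X_t^{0,z}\le y)-\mathbf 1_{z\le y}\big),
\]
and the analogous formula holds for $\mathcal P_t$. By Lemma \ref{loc}, the terms with $|z-y|>N^\zeta(\sqrt t+t_0)$ have a negligible sum. If $\sqrt t\le N^{7/10}$ we bound the remaining terms trivially. Otherwise we apply (b) to each $z$ within distance $CN^{1+\zeta}$ of $W$.
\end{proof}

\begin{cor}\label{grad}
For $t_0\le u<t$ and $|y|\le N^3$ we have $\sup_z\E[J_{u,t}(y,z)\,|\,\F_u]\prec s_0^2/\sqrt{t-u}$.
\end{cor}
\begin{proof}
We may assume that $\sqrt{t-u}\ge s_0^2$ and $|z|<N^4-1$. By \eqref{J}, $J_{u,t}(y,z)$ is at most the $P^\omega$-probability that $X^{u,z}$ and $X^{u,z+1}$ have not met by time $t$.

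Let $S_0=s_0^2$ and $S_{i+1}=S_i^{1/(1-\gamma)}\wedge\sqrt{t-u}$. This sequence reaches $\sqrt{t-u}$ after a bounded number of steps. At time $u+S_i^2$ the distance between the walks is $\prec S_i$. By Lemma \ref{clt}(a), the conditional probability that they do not meet between that time and $u+S_{i+1}^2$ is $\prec S_i/S_{i+1}$. (This bound is trivial if $S_{i+1}\le2S_i$.) We multiply these estimates.
\end{proof}

\subsection{Replacement Lemma}
In this subsection $N^{1-2\delta}\le L\le N^{1-\delta/2}$. For a functional $Y$ of the trajectory, $\partial_{u,z}Y$ denotes its derivative with respect to $h_u(z)$, the noise and the trajectory before time $u$ being fixed.

\begin{lem}\label{sens}
Let $u,u'\ge t_0$ with $|u-u'|\le2L^2$, and let $|x|\le N^3$. Let $\xi$ be an increment of $X^{u',x}$ within $[u',u'+2L^2]$. Let $Y=E^\omega f(\xi)$, where $f$ is a polynomial of degree at most two with coefficients bounded by $N^2$. Then $|\partial_{u,z}Y|\le N^{10}$ for all $z$, and
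\[
\sum_{z:\,|z-x|\ge LN^\sigma/2}(1+|z|)^2\,\|\partial_{u,z}Y\|_{L^2(\PP)}\quad\text{is negligible.}
\]
\end{lem}
\begin{proof}
The jump rates are bounded below and are Lipschitz functions of the field. We differentiate the likelihood of the path of the walk and use the Cauchy--Schwarz inequality. This gives
\[
|\partial_{u,z}Y|^2\le C\,E^\omega[f(\xi)^2]\;E^\omega\int_{u\vee u'}^{u'+2L^2}\max_{|y-X^{u',x}_v|\le2}J_{u,v}(y,z)^2\,dv,
\]
and the first claim follows. For $z>x$, \eqref{J} gives $J_{u,v}(y,z)\le P^\omega(X_v^{u,z}\le y)$. Hence the mean of the integrand is at most $\PP(X_v^{u,z}\le X_v^{u',x}+2)$. By Lemma \ref{loc} this is negligible when $LN^\sigma/2\le z-x\le N^3$. For $z-x>N^3$ it is at most $e^{-c(z-x)}$, because the rates are bounded. The case $z<x$ is symmetric.
\end{proof}

The next result improves (G2) and (G3) once the system has evolved for a time much longer than $L^2$.

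\begin{lem}[Replacement Lemma]\label{repl}
Let $4L^2\le t\le N^2$ and $\xi=X_{t+L^2}-X_t$. There is a number $V=V(\rho,L,t)\prec L^{2-\kappa}$ such that, whenever $\|\eta\|_N\le1$,
\begin{align}
|\E_\eta\xi|&\le N^{14\sigma}(L^2/t)^{3/4}\,L^{1-2\kappa},\label{r1}\\
\big|\E_\eta\xi^2-2D_L(\rho)L^2-V\big|&\le N^{14\sigma}(L^2/t)^{1/4}\,L^{2-\kappa}.\label{r2}
\end{align}
\end{lem}
\begin{proof}
Let $f(\xi)$ be either $\xi/L^{1-2\kappa}$ or $(\xi^2-2D_L(\rho)L^2)/L^{2-\kappa}$. Put
\[
G_x(\eta)=\E_\eta f\big(X^{0,x}_{2L^2}-X^{0,x}_{L^2}\big),\qquad t'=t-L^2,\qquad t''=t-2L^2.
\]

\emph{Step 1: separating the walk from the field.} The Markov property gives
\[
\E_\eta f(\xi)=\E_\eta\sum_xP^\omega(X_{t'}=x)\,G_x(\eta_{t'}).
\]
Let $|x|,|y|\le N^3$. By (G2) or (G3), applied at time $t$, we have $G_x(\eta_{t'})\prec1$. Now start walks from $x$ and $y$ at time $t'$ and merge them when they meet. By Lemma \ref{clt}(a),
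\[
G_x(\eta_{t'})-G_y(\eta_{t'})\prec|x-y|/L+L^{-\gamma}.
\]
By Lemmas \ref{loc} and \ref{clt}(b), the expected Wasserstein distance between $P^\omega(X_{t'}\in\cdot)$ and $q_{t'}$ is $\prec N^{1-\gamma}$. Therefore
\begin{equation}\label{dec}
\E_\eta f(\xi)=\sum_{|x|\le N^2}q_{t'}(x)\,\E_\eta G_x(\eta_{t'})+O(N^{-\gamma/5}).
\end{equation}

\emph{Step 2: changing the initial configuration.} Let $\|\eta\|_N,\|\eta'\|_N\le2$ and $|x|\le N^2$. Let $w$ be the difference of the two height functions, and $W=\{y:|y-x|\le LN^\sigma\}$. We claim that
\begin{equation}\label{forget}
\E_\eta G_x(\eta_{t'})-\E_{\eta'}G_x(\eta_{t'})\prec N^\sigma L^{-1/2}\osc_W\mathcal P_{t''}w+N^{-\gamma/5}.
\end{equation}
All configurations on the segment between $\eta$ and $\eta'$ have norm at most $2$. So it suffices to bound the derivative along this segment. Adding a constant to the heights has no effect, so this derivative is
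\[
\E\sum_z\hat w(z)\,\partial_{t'',z}G_x(\eta_{t'}),\qquad\text{where }\hat w=J_{0,t''}w-J_{0,t''}w(x).
\]
Since $|\hat w(z)|\le N^C(1+|z|)^2$, Lemma \ref{sens} shows that the sum over $z\notin W$ is negligible.

To the remaining part we apply \eqref{bismut} on $[t'',t']$ with $v=\hat w\mathbf 1_W$. Write $W=[z_1,z_2)$. By Jensen's inequality, \eqref{J} and Lemma \ref{loc}, for $r\in[t'',t']$ we have
\[
\sum_y\big(J_{t'',r}v(y)\big)^2\le\|v\|_\infty^2\sum_yJ_{t'',r}\mathbf 1_W(y)=\|v\|_\infty^2\,E^\omega\big[X_r^{t'',z_2}-X_r^{t'',z_1}\big]\prec\|v\|^2_\infty|W|.
\]
Recall that $G_x(\eta_{t'})\prec1$. By the Cauchy--Schwarz inequality and It\^o's isometry, the derivative is $\prec L^{-1}|W|^{1/2}\,\E\|v\|_\infty$, up to a negligible term.

It remains to estimate $\|v\|_\infty$. Let $w_1$ be the moving average of $w$ over $R=\lceil N^{1-\gamma/2}\rceil$ sites. Up to the weight $1+|z|/N^p$, we have $|w-w_1|\le Cm_N(R)$, and the increments of $w_1$ are at most $Cm_N(R)/R$. Lemma \ref{clt}(c), applied to $w_1$, gives
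\[
\E\sup_W|J_{0,t''}w-\mathcal P_{t''}w|\prec m_N(R)\le N^{1/2-\gamma/4+10\sigma}.
\]
This proves \eqref{forget}, because $\delta+11\sigma-\gamma/4<-\gamma/5$.

\emph{Step 3: conclusion.} Let $S=\sqrt t$. Summation by parts against $q_{t''}$ shows that on $W$ the first and second differences of $\mathcal P_{t''}w$ are bounded by $Cm_N(S)/S$ and $Cm_N(S)/S^2$ respectively. Moreover $m_N(S)\le N^{10\sigma}S^{1/2}$. The errors $N^{-\gamma/5}$ in \eqref{dec} and \eqref{forget} are smaller than $(L/S)^{3/2}$.

For \eqref{r2} we take $\eta'\equiv\rho$. The right-hand side of \eqref{forget} is then $O(N^{12\sigma}(L/S)^{1/2})$. By translation invariance $\E_\rho G_x(\eta_{t'})$ does not depend on $x$. We call it $V/L^{2-\kappa}$, and \eqref{r2} follows from \eqref{dec}.

For \eqref{r1} we take $\eta'(y)=\eta(2x-y)$. Now $f$ is odd, so reflection invariance gives $\E_{\eta'}G_x(\eta_{t'})=-\E_\eta G_x(\eta_{t'})$. The first difference of $\mathcal P_{t''}w$ is $\mathcal P_{t''}(\eta-\eta')$, which vanishes at $x$. Hence
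\[
\osc_W\mathcal P_{t''}w\le C|W|^2m_N(S)/S^2.
\]
By \eqref{forget}, $\E_\eta G_x(\eta_{t'})\prec N^{13\sigma}(L/S)^{3/2}$. We conclude again by \eqref{dec}.
\end{proof}

\section{The induction step}\label{s7}

We now prove Proposition \ref{step}. Fix $\rho$, and put $K=N^\delta$ and $L=N/K$.

\subsection{Proof of (G1)--(G4)}
Let $\|\eta\|_N\le1$ and $t\le N^2$. The bounds (G2)--(G4) are trivial for $t\le t_0$, so we assume $t>t_0$. Let $t_k=(t_0+kL^2)\wedge t$ and $\xi_k=X_{t_{k+1}}-X_{t_k}$. There are at most $K^2+1$ non-trivial steps. We write
\[
X_t=M+R,\qquad M=\sum_k\big(\xi_k-\E[\xi_k|\F_{t_k}]\big).
\]
By Proposition \ref{reg}, (G2) and (G3),
\begin{equation}\label{MR}
R\prec t_0+K^2L^{1-2\kappa}\le2N^{1-2\kappa+2\delta},\qquad\E M^2\le3N^2.
\end{equation}

\emph{(G1).} The bound on $R$ also holds for its partial sums, and the oscillation of $X$ within each step is $\prec L$. So (G1) follows from Kolmogorov's maximal inequality for $M$.

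\emph{(G2).} We use (G2) on the scale $L$ for the first four steps and for the last one, and \eqref{r1} for the others. This gives
\[
|\E X_t|\le Ct_0+CN^{14\sigma}L^{1-2\kappa}\sum_{1\le k\le K^2}k^{-3/4}\le Ct_0+CN^{14\sigma}K^{1/2}L^{1-2\kappa}.
\]
This is $o(N^{1-2\kappa})$, since $N^{14\sigma}K^{1/2}=o(K^{4/5})$.

\emph{(G3).} The standing assumptions also hold with $N_1$ in place of $N$, so Lemma \ref{repl} is available for $N_1$. Let $V=V(\rho,L,KL^2)$ be the number it provides, and define
\[
D_N(\rho)=D_L(\rho)+\frac V{2L^2}.
\]
By \eqref{cauchy}, $D_N(\rho)-\bar D\prec L^{-\kappa}$.

Consider a complete step with $k\ge K$. By Proposition \ref{reg}, at time $t_k-KL^2$ the configuration seen from the walk has $\|\cdot\|_{N_1}\le1$ w.o.p. By the Markov property and \eqref{r2},
\[
|\E\xi_k^2-2D_N(\rho)L^2|\le2N^{14\sigma}K^{-1/4}L^{2-\kappa}.
\]
For each of the remaining $O(K)$ steps, (G3) on the scale $L$ gives $\E\xi_k^2-2D_N(\rho)(t_{k+1}-t_k)\prec L^{2-\kappa}$. By \eqref{MR} and (G2), we also have $\E X_t^2-\sum_k\E\xi_k^2\prec N^{2-2\kappa+2\delta}$. Altogether,
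\[
\E X_t^2-2D_N(\rho)t\prec N^{14\sigma}K^{7/4}L^{2-\kappa}+N^{2-2\kappa+2\delta}.
\]
Both terms are smaller than $N^{2-\kappa}=K^{19/10}L^{2-\kappa}$ by a power of $N$.

\emph{(G4).} Let $X'$ be a second walk from the origin, with increments $\xi'_k$. Martingale increments of different steps are orthogonal, so
\[
\E\big[(E^\omega M)^2\big]=\sum_k\E\operatorname{Cov}(\xi_k,\xi'_k\,|\,\F_{t_k}).
\]
On the event $\{X_{t_k}=x,\ X'_{t_k}=x'\}$, the covariance equals $\operatorname{Cov}(Y_x,Y_{x'}|\F_{t_k})$, where $Y_x=E^\omega[X^{t_k,x}_{t_{k+1}}-x]$. By (G4) on the scale $L$, it is $\prec L^{2-\kappa}$. By \eqref{clark}, its $L^1$ norm is at most
\[
2\int_{t_k}^{t_{k+1}}\sum_z\|\partial_{u,z}Y_x\|_{L^2}\,\|\partial_{u,z}Y_{x'}\|_{L^2}\,du.
\]
If $|x-x'|\ge LN^\sigma$, every $z$ is at distance at least $LN^\sigma/2$ from $x$ or from $x'$. The last display is then negligible by Lemma \ref{sens}. By Lemma \ref{clt}(a), for $k\ge1$,
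\[
\PP\big(|X_{t_k}-X'_{t_k}|<LN^\sigma\big)\prec N^\sigma k^{-1/2}+L^{-\gamma}.
\]
Summing over $k$ and using \eqref{MR}, we obtain
\[
\E\big[(E^\omega X_t)^2\big]\prec N^\sigma KL^{2-\kappa}+N^{2-4\kappa+4\delta}.
\]
This is again smaller than $N^{2-\kappa}$ by a power of $N$.

\subsection{Proof of (G5)}
Let $\Theta$ be given by \eqref{Theta} with $N$ in place of $L$, and let $h_0=\Theta_0$. Put $Q=[-N^3,N^3]\times[0,N^2]$ and $b=N^{1/2+\sigma/4}$. We first show that
\begin{equation}\label{half}
\PP\big(\textstyle\sup_Q|h-\Theta|\le b\big)\ge1/2.
\end{equation}

\emph{The mean.} The solution started from $x\mapsto\rho x$ has mean $\rho x$ at all times, since the mean current vanishes by reflection symmetry. We interpolate linearly between this initial condition and $\Theta_0$. Their difference $w=N^{1/2+\sigma}f(\cdot/N)$ has increments at most $N^{-1/2+\sigma}$. So all configurations on the segment have $\|\cdot\|_N\le1$. The derivative of $\E h_t(x)$ along the segment is $\E J_{0,t}w(x)$. By Lemma \ref{clt}(c) and the bound on $D_N-\bar D$, we get $|\E h_t(x)-\Theta_t(x)|\le N^{1/2}$ in $Q$.

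\emph{The fluctuations.} By \eqref{clark}, $h_t(x)-\E h_t(x)$ is the terminal value of a continuous martingale. Since $J$ is stochastic, Corollary \ref{grad} bounds its quadratic variation by
\[
2\int_0^t\sum_z\E[J_{u,t}(x,z)|\F_u]^2\,du\le2t_0+2\int_{t_0\wedge t}^t\sup_z\E[J_{u,t}(x,z)|\F_u]\,du\prec s_0^2N.
\]
Hence $h_t(x)-\E h_t(x)\prec N^{1/2+\sigma/10}$. We use this at all sites of $Q$ and at all times in $N^{-10}\Z$. By \eqref{rough}, between two such times $h$ varies by at most $1$ w.o.p. This proves \eqref{half}.

\emph{Improving the probability.} The heat semigroup preserves the bounds on $f$. So \eqref{half} also holds for the solution started from $\Theta_u$ at any time $u\le N^2$.

Let $\bar h$ be the solution in $Q$ which equals $\Theta$ on $\partial Q$. Let $T_k$ be the first time at which $\max_x(\bar h-\Theta)\ge3kb$. On $\{T_k\le N^2\}$, start a solution $h'$ on $\Z$ from $\Theta_{T_k}$ at time $T_k$. With conditional probability at least $1/2$, we have $|h'-\Theta|\le b$ in the rest of $Q$. On that event the maximum principle gives
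\[
\bar h\le h'+(3k+1)b\le\Theta+(3k+2)b,
\]
so that $T_{k+1}>N^2$. The lower bound is symmetric. Therefore
\[
\PP\big(\textstyle\sup_Q|\bar h-\Theta|\ge3kb\big)\le2^{1-k}.
\]
We take $k=\lfloor N^{\sigma/4}/6\rfloor$.

Finally, $h-\bar h$ solves \eqref{lin} in $Q$ and vanishes at time $0$. Its supremum over the sides of $Q$ has polynomially bounded mean, so it is at most $e^N$ with probability at least $1-e^{-N/2}$. A walk with bounded rates travels from $[-N,N]$ to the sides within a time $N^2$ with probability at most $e^{-N^2}$. Hence $|h-\bar h|\le1$ for $|x|\le N$ on that event. This gives (G5) and completes the proof of Proposition \ref{step}. \qed

\appendix
\section{Analysis tools}\label{app}

\subsection{Comparison of solutions}
By \eqref{ass}, the difference $d$ of two solutions of \eqref{height} satisfies
\begin{equation}\label{lin}
\partial_td(x)=a^+_t(x)\,[d(x+1)-d(x)]+a^-_t(x)\,[d(x-1)-d(x)],\qquad a^\pm\in[\tfrac12,\tfrac32].
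\end{equation}

\begin{lem}\label{mp}
Let $d$ solve \eqref{lin} in a rectangle $Q$.
\begin{enumerate}
\item[(a)] $\max_Qd=\max_{\partial Q}d$.
\item[(b)] Suppose that $d\le0$ on the left side and $d\ge0$ on the right side. If at the initial time there is no pair $x<y$ with $d(x)>0>d(y)$, then there is no such pair at any later time.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) is the usual maximum principle. For (b), the positive and negative parts $d^\pm$ are subsolutions. So $d^+(x)d^-(y)$ is a subsolution of the corresponding two-particle equation on $\{x<y\}$. It vanishes initially, on the diagonal, and when $x$ is on the left side or $y$ is on the right side. Hence it vanishes identically.
\end{proof}

\begin{lem}\label{crude}
With overwhelming probability, for all $x\in\Z$ and $t\le N^{21/10}$,
\[
|h_t(x)-\mathbf E\,h_0(Y)|\le N^4\log(2+|x|).
\]
Here $\mathbf E$ averages over an auxiliary variable $Y$ with mean $x$, such that $|Y-x|$ is dominated by a Poisson variable with parameter $3t$.
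\end{lem}
\begin{proof}
Normalize $B_0=0$ and put $\tilde h=h-\sqrt2B$. The function $j$ is Lipschitz and $j(a,b)/(a-b)\in[\frac12,\frac32]$. Hence
\[
\partial_t\tilde h(x)=a_t(x)\Delta\tilde h(x)+O\big(\max_{|y-x|\le1}|B_t(y)|\big),\qquad a_t(x)\in[\tfrac12,\tfrac32].
\]
Moreover $|B_t(y)|\le N^{11/10}\log(2+|y|)$ for all $y$ and $t\le N^{21/10}$, w.o.p. The claim follows from Duhamel's formula, which also bounds the moments of the error by powers of $N$.
\end{proof}

\subsection{Derivative formulas}
The functionals $Y$ used above are Malliavin differentiable, since the drift has bounded derivatives. The derivative at $(u,z)$ is $\sqrt2\,\partial_{u,z}Y$. The Clark--Ocone formula \cite[Section 1.3]{Nua} reads
\begin{equation}\label{clark}
Y-\E[Y|\F_u]=\sqrt2\sum_z\int_u^\infty\E[\partial_{r,z}Y\,|\,\F_r]\,dB_r(z).
\end{equation}
Let $Y$ be a function of $\eta_{u'}$, where $u'>u$, and let $v$ be $\F_u$-measurable with finite support. By the chain rule, $\sum_zv(z)\partial_{u,z}Y=\sum_yJ_{u,r}v(y)\,\partial_{r,y}Y$ for every $r\in[u,u']$. Averaging over $r$ and using \eqref{clark}, we obtain the Bismut--Elworthy--Li formula
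\begin{equation}\label{bismut}
\E\Big[\sum_zv(z)\partial_{u,z}Y\,\Big|\,\F_u\Big]=\frac1{\sqrt2\,(u'-u)}\,\E\Big[Y\sum_y\int_u^{u'}J_{u,r}v(y)\,dB_r(y)\,\Big|\,\F_u\Big].
\end{equation}

\subsection{The hydrodynamic equation}
\begin{lem}\label{pdelem}
Let $D:\R\to[1/2,2]$ be uniformly H\"older continuous. Then \eqref{pde} has a unique weak solution $\varrho$. The functions $H^k$ of Section \ref{s4} have bounded derivatives of all positive orders on $[0,T]\times\R$, and $\sup_k\|\partial_u^2H^k\|_\infty<\infty$ for fixed $\tilde H_0$. As $k\to\infty$ and $\tilde H_0\to H_0$,
\[
\int G\,\partial_uH^k(t,\cdot)\,du\to\int G\,\varrho(t,\cdot)\,du
\]
uniformly in $t\le T$, for every $G\in C_c^1(\R)$.
\end{lem}
\begin{proof}
The difference of two weak solutions has a primitive $Z$ of linear growth such that $\partial_tZ=\partial_u(a\,\partial_uZ)$, with $a\in[1/2,2]$ and $Z(0,\cdot)=0$. Gronwall's inequality for $\int Z^2e^{-|u|}du$ gives uniqueness.

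The existence and smoothness of $H^k$ are classical \cite[Chapter V]{LSU}. The function $\partial_uH^k$ solves a uniformly parabolic equation in divergence form and is bounded by $\|g\|_\infty$. By the De Giorgi--Nash estimate \cite[Chapter III]{LSU}, it is H\"older continuous uniformly in $k$. The same is then true of $D^k(\partial_uH^k)$, and Schauder's estimate \cite[Chapter IV]{LSU} bounds $\partial_u^2H^k$.

For positive times the H\"older estimate does not depend on $\tilde H_0$ either. So the functions $\partial_uH^k$ are precompact, and every limit point is a weak solution of \eqref{pde}. The weak formulation gives equicontinuity in time of the integrals against $G$, and the convergence follows from uniqueness.
\end{proof}

\end{document}
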